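\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\C}{\mathbb C}
\newcommand{\vol}{\operatorname{vol}}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{rem}[theo]{Remark}

\begin{document}

\begin{center}
{\LARGE On the Intersections and Self-Intersections}\\[2mm]
{\LARGE of Entire Curves in Complex Tori}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\tableofcontents

\section{Introduction}

The value distribution of entire curves in a compact complex torus $A$
is well understood when the target is a divisor. Much less is known when
the target is a second entire curve. Such a curve need not be closed, so
it has in general neither a defining equation nor a homology class.
Nevertheless, if $\dim A=2$, one expects two entire curves to meet as
compact curves do, and one expects a single curve to meet itself. Call a
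curve \emph{straight} if its lift to $\C^2$ lies in an affine line.

\medskip\noindent
{\bf Problem:} {\it Let $A$ be a complex torus of dimension two. Must two
nonconstant entire curves in $A$ intersect, unless they are straight and
parallel? Must an injective entire curve in $A$ be straight?}
\medskip

We know of no place where this is stated as a conjecture. It is the case
left open by two lines of work.

The first concerns intersections. Lang conjectured that a nonconstant
entire curve in an abelian variety meets every ample divisor. This was
proved by Ax \cite{Ax} for one-parameter subgroups and by Siu and Yeung
\cite{SY} in general. The quantitative form is due to Noguchi, Winkelmann
and Yamanoi \cite{NWY}. For two entire curves $f,g$, however, one asks
whether the map $f(s)-g(t)$ from $\C^2$ to $A$ attains a given
\emph{point}. The equidistribution theory of Chern \cite{Ch} and Wu
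\cite{Wu} reaches almost every point, under a growth hypothesis. For
arbitrary maps the exceptions are real: Buzzard and Lu \cite{BL}
constructed maps $\C^2\to A$ of generic rank two which omit any
prescribed finite set.

The second concerns injectivity. Alarc\'on and Forstneri\v c
\cite[Section~2]{AF2} showed that, in an Oka-1 manifold of dimension at
least three, holomorphic discs can be approximated by injective entire
curves. This applies to tori. In dimension two their theorem gives only
immersions, although $\C^2$ itself contains even dense injective entire
curves \cite{AF1}.

We answer both questions affirmatively, with no assumption on the growth
of the curves or on the algebraicity of $A$. Theorem~\ref{bezout} gives
infinitely many transversal intersections, counted as pairs of
parameters. Theorem~\ref{inj} states that every injective entire curve
in $A$ is a translate of a one-parameter subgroup. It also shows that a
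curve which is not straight has at least $cr^6$ self-crossings in the
disc of radius $r$, and that the exponent $6$ is optimal.

Both theorems come from results which hold in every dimension $n$.
By Theorem~\ref{picard}, a sum $f_1(s_1)+\dots+f_n(s_n)$ of entire curves
in an $n$-dimensional torus is surjective as soon as its Jacobian is not
identically zero. Theorem~\ref{count} bounds the number of preimages of
\emph{every} point from below by their average number, up to a
logarithmic factor and outside a small set of radii, if no curve lies in a
hyperplane. Theorem~\ref{sharp} replaces this factor by $1-o(1)$ under a
growth condition. We do not prove that last estimate without the
condition, and we prove no upper bounds (for their failure in the
transcendental B\'ezout problem see \cite{CS}).

The method is to show that a sum of curves has holomorphic inverses over
arbitrarily large balls of $\C^n$, which cannot avoid the lattice. We find
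these balls by maximizing a weighted derivative, as in Landau's proof of
Bloch's theorem and in Brody's lemma \cite{Br}. In several variables this
usually requires bounded distortion, as in Bochner's theorem \cite{Bo}.
Here the separation of variables takes its place. Each column of the
Jacobian matrix can be varied by itself, and this forces the cofactors to
be small compared with the largest values of the determinant.

Section~2 contains the classical tools. In Section~3 we fix the notation
and construct the local inverses. Surjectivity is proved in Section~4 and
the counting estimates in Section~5. Section~6 returns to dimension two.

\section{Some Tools from Function Theory}

We write $|\cdot|$ for the Euclidean norm of vectors and of linear forms,
and $D_r=\{s\in\C:|s|<r\}$. A \emph{section} of a holomorphic map $\Psi$
over a set $U$ is a holomorphic map $\psi$ on $U$ with
$\Psi\circ\psi=\mathrm{id}$. Source and target will always have the same
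dimension. Thus $\Psi$ is locally biholomorphic along the image of a
section, and two sections over a ball which agree at one point coincide.

The first lemma is Brody's reparametrization \cite{Br}, in the form used
for tori by Green \cite{Gr}.

\begin{lem}\label{brody}
Let $F:\C\to\C^n$ be entire and nonconstant. There are a unit vector $v$
and affine maps $h_k:\C\to\C$ such that $F(h_k(z))-F(h_k(0))\to zv$
locally uniformly on $\C$.
\end{lem}

\begin{proof}
Let $M_k$ be the maximum of $(k-|t|)|F'(t)|$ on $\overline D_k$, attained
at $t_k$. Then $M_k\to\infty$. Put $h_k(z)=t_k+z/|F'(t_k)|$. For $|z|<M_k$
we have $k-|h_k(z)|\ge(k-|t_k|)(1-|z|/M_k)$, and therefore
\[
|(F\circ h_k)'(z)|\le(1-|z|/M_k)^{-1},\qquad |(F\circ h_k)'(0)|=1 .
\]
By the theorems of Montel and Liouville, a subsequence of these
derivatives converges to a constant unit vector.
\end{proof}

\begin{lem}\label{lift}
Let $\|\cdot\|$ be a norm on $\C^n$, and let $\Psi$ be a holomorphic map to
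$\C^n$ defined near $\{\|x\|\le\varepsilon\}$. Suppose that on this set
$D\Psi$ is invertible and $\|D\Psi(x)^{-1}z\|\le M|z|$ for all $z$. Then
$\Psi$ has a section over the open ball of radius $\varepsilon/M$ about
$\Psi(0)$, with values in $\{\|x\|<\varepsilon\}$, which sends $\Psi(0)$ to
$0$.
\end{lem}

\begin{proof}
For $|z|<\varepsilon/M$ solve $\dot x=D\Psi(x)^{-1}z$, $x(0)=0$. The speed
is at most $M|z|<\varepsilon$. So the solution exists up to time $1$, stays
in $\{\|x\|<\varepsilon\}$ and depends holomorphically on $z$. It satisfies
$\Psi(x(1))=\Psi(0)+z$.
\end{proof}

We need the following variant of Borel's growth lemma.

\begin{lem}\label{borel}
Let $u\ge1$ be continuous, increasing and unbounded on $[x_0,\infty)$.
Outside a set of finite measure, all $x\ge x_0+1$ satisfy
\[
u(x)-u\bigl(x-u(x)^{-3}\bigr)\le 1/u(x).
\]
\end{lem}

\begin{proof}
Let $E_k$ be the set of exceptional $x$ with $k\le u(x)<k+1$. If
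$x,x'\in E_k$ and $x'-x\ge k^{-3}$, then $u(x')-u(x)>1/(k+1)$. Hence a
$k^{-3}$-separated subset of $E_k$ has at most $k+1$ points. The measure of
$E_k$ is thus at most $2(k+1)k^{-3}$, which is summable.
\end{proof}

Finally we quote a fact from linear algebra \cite{Ra}.

\begin{theo}[Rado]\label{rado}
Subspaces $W_1,\dots,W_m$ of a finite-dimensional vector space contain
linearly independent vectors $v_i\in W_i$ if and only if
$\dim\sum_{i\in T}W_i\ge|T|$ for every $T\subset\{1,\dots,m\}$.
\end{theo}

\section{Setup and Local Inverses}

Let $A=\C^n/\Lambda$ be a compact complex torus, $\pi:\C^n\to A$ the
projection, and $\delta$ the diameter of $A$ in the flat metric. Let
$F_1,\dots,F_n$ be holomorphic maps to $\C^n$. In this section they need
only be defined near $\overline D_r$. Put
\[
\Phi(s)=\sum_{i=1}^nF_i(s_i),\qquad \varphi=\pi\circ\Phi,\qquad
J(s)=\det\bigl(F_1'(s_1),\dots,F_n'(s_n)\bigr).
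\]
For $a\in A$ we count the regular preimages:
\[
\nu(r,a)=\#\{s\in D_r^n:\ \varphi(s)=a,\ J(s)\ne0\}.
\]
By the area formula, the mean value of $\nu(r,a)$ over $a\in A$ is
\[
V(r)=\frac{I(r)}{\vol A},\qquad\text{where } I(r)=\int_{D_r^n}|J|^2 .
\]
We shall use the weighted Jacobian and its maximum,
\[
P(s)=|J(s)|\prod_{i=1}^n(r-|s_i|),\qquad B(r)=\max_{\overline D_r^{\,n}}P ,
\]
and the \emph{width}
\[
w(r)=\min_i\ \min_{|\ell|=1}\ \max_{|\sigma|\le r/2}\
\frac r2\,\bigl|\ell(F_i'(\sigma))\bigr| ,
\]
where $\ell$ runs over complex linear forms. The sub-mean value inequality
on the polydisc with centre $s$ and radii $r-|s_i|$ gives
\begin{equation}\label{mean}
\pi^nB(r)^2\le I(r).
\end{equation}

Let $W_i$ be the linear span of the values of $F_i'$. By multilinearity,
$J\not\equiv0$ if and only if there are independent vectors $v_i\in W_i$.
We call $F_i$ \emph{nondegenerate} if $W_i=\C^n$, that is, if its image
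lies in no affine hyperplane. All $F_i$ are nondegenerate if and only if
$w(r)>0$, and in that case $B(r)>0$.

The next lemma is the point where the separation of variables is used.

\begin{lem}\label{inverse}
Assume $w(r)>0$. Let $0<\theta\le1$, and let $s\in D_r^n$ satisfy
$P(s)\ge\theta B(r)$. Then $\Phi$ has a section $\psi_s$ over the ball of
radius $2^{-2n-3}\theta^2w(r)$ about $\Phi(s)$, with values in $D_r^n$ and
with $\psi_s(\Phi(s))=s$.
\end{lem}

\begin{proof}
Write $B=B(r)$, $w=w(r)$ and $d_j=r-|s_j|$. For $\|x\|=\max|x_j|\le1$ put
\[
s_j(x)=s_j+\tfrac12d_jx_j,\qquad \Psi(x)=\Phi(s(x)),\qquad K=\det D\Psi .
\]
Since $r-|s_j(x)|\ge d_j/2$, we have
\begin{equation}\label{upper}
|K(x)|\le P(s(x))\le B ,
\end{equation}
while $|K(0)|\ge2^{-n}\theta B$. The Schwarz lemma gives
$|K(x)-K(0)|\le2B\|x\|$. Hence
\begin{equation}\label{lower}
|K(x)|\ge2^{-n-1}\theta B\qquad\text{for }\|x\|\le\varepsilon:=2^{-n-2}\theta .
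\end{equation}

Fix such an $x$. Let $\ell_i(z)$ be the determinant of the matrix obtained
from $D\Psi(x)$ by replacing its $i$-th column with $z$. The other columns
are the vectors $\frac12d_jF_j'(s_j(x))$. Apply the inequality $P\le B$ at
the point obtained from $s(x)$ by replacing its $i$-th coordinate with
$\sigma$. This gives
\[
\frac r2\,\bigl|\ell_i(F_i'(\sigma))\bigr|\le B\qquad\text{for }|\sigma|\le r/2 .
\]
By the definition of the width, $|\ell_i|\le B/w$. By Cramer's rule the
$i$-th coordinate of $D\Psi(x)^{-1}z$ is $\ell_i(z)/K(x)$, so
\[
\|D\Psi(x)^{-1}z\|\le\frac{2^{n+1}}{\theta w}\,|z| .
\]
The assertion follows from Lemma~\ref{lift}.
\end{proof}

Sections over balls of radius greater than $\delta$ allow us to move
preimages of one point of $A$ to preimages of any other.

\begin{lem}\label{move}
Let $0<\theta\le1$ and assume $2^{-2n-3}\theta^2w(r)>\delta$. Put
$S=\{s\in D_r^n:P(s)\ge\theta B(r)\}$. Then for every $a\in A$
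\[
\nu(r,a)\ge\frac1{\vol A}\int_S|J|^2 .
\]
\end{lem}

\begin{proof}
Given $a'\in A$, choose $z\in\C^n$ with $\pi(z)=a-a'$ and $|z|\le\delta$.
The map
\[
s\longmapsto\psi_s(\Phi(s)+z)
\]
sends $S\cap\varphi^{-1}(a')$ into the set counted by $\nu(r,a)$. Suppose
that $s$ and $s'$ have the same image. Applying $\Phi$ gives
$\Phi(s)=\Phi(s')$. So $\psi_s$ and $\psi_{s'}$ are sections over the same
ball which agree at a point. They coincide, and $s=s'$. Thus
$\nu(r,a)\ge\#(S\cap\varphi^{-1}(a'))$. Now average over $a'$ and use the
area formula.
\end{proof}

\begin{prop}\label{basic}
Put $c_n=4^{-(n^2+3n+1)}$. If $w(r)>2^{4n+5}\delta$, then for every $a\in A$
\[
\nu(r,a)\ge c_n\,\frac{\pi^nB(r)^2}{\vol A}>0 .
\]
\end{prop}

\begin{proof}
Choose $s$ with $P(s)=B(r)$, and use the notation of the proof of
Lemma~\ref{inverse} with $\theta=1$. By (\ref{upper}) and (\ref{lower}),
\[
P(s(x))\ge|K(x)|\ge2^{-n-1}B(r)\qquad\text{for }\|x\|\le2^{-n-2}.
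\]
Now apply Lemma~\ref{move} with $\theta=2^{-n-1}$. The set $S$ contains all
these points $s(x)$, so
\[
\int_S|J|^2\ge\int_{\|x\|\le2^{-n-2}}|K|^2
\ge\pi^n4^{-n(n+2)}\,4^{-n-1}B(r)^2 .\qedhere
\]
\end{proof}

\section{Surjectivity of Sums of Entire Curves}

From now on the $F_i$ are entire. The following theorem allows degenerate
curves.

\begin{theo}\label{picard}
Assume $J\not\equiv0$. For every $R>0$ the map $\Phi$ has a section over
some ball of radius $R$. Consequently $\varphi$ takes every value in $A$ at
infinitely many points where $J\ne0$.
\end{theo}

\begin{proof}
The second assertion follows from the first, because the number of points
of $\pi^{-1}(a)$ in a ball tends to infinity with its radius, uniformly in
the centre.

We prove the first assertion by induction on $n$, starting from the
trivial case $n=0$. We may assume $F_i(0)=0$, so that
$F_i(\C)\subset W_i$. By starting with a larger radius, we may take the
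sections supplied by induction to be holomorphic near closed balls.

\medskip\noindent
{\bf Case 1:} {\it For some nonempty proper subset
$T\subset\{1,\dots,n\}$, the space $U=\sum_{i\in T}W_i$ has dimension $|T|$.}

Write $\Phi=\Phi_1(s')+\Phi_2(s'')$, where $\Phi_1$ is the sum over $T$ and
takes values in $U$. Let $q$ be the orthogonal projection onto $U^\perp$.
With respect to $U\oplus U^\perp$ the matrix $D\Phi$ is block triangular.
Hence neither $\Phi_1$ nor $q\Phi_2$ has identically vanishing Jacobian,
and the induction hypothesis applies to both.

Let $\psi_2$ be a section of $q\Phi_2$ over a closed ball in $U^\perp$ with
centre $y_0$ and radius $R$. Then $\Phi_2(\psi_2(y))=m(y)+y$, where $m$ is
holomorphic with values in $U$, say $|m|\le M$. Let $\psi_1$ be a section
of $\Phi_1$ over a ball in $U$ with centre $u_0$ and radius $R+M$. Then
\[
u+y\longmapsto\bigl(\psi_1(u-m(y)),\,\psi_2(y)\bigr)
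\]
is a section of $\Phi$ over the ball of radius $R$ about $u_0+y_0$.

\medskip\noindent
{\bf Case 2:} {\it There is no such subset.}

Since $J\not\equiv0$, we then have $\dim\sum_{i\in T}W_i\ge|T|+1$ for every
nonempty proper subset $T$. Apply Lemma~\ref{brody} to $F_1$, obtaining $v$
and $h_k$. Let $q$ be the orthogonal projection onto $v^\perp$, and put
$\Phi_2=\sum_{i\ge2}F_i(s_i)$. The projection lowers dimensions by at most
one, so $qW_2,\dots,qW_n$ satisfy the condition of Theorem~\ref{rado}.
Thus the Jacobian of $q\Phi_2$ is not identically zero.

By induction $q\Phi_2$ has a section $\psi_2$ over a closed ball in
$v^\perp$ with centre $y_0$ and radius $4R$. Write
$\Phi_2(\psi_2(y))=m(y)v+y$, with $m$ a bounded holomorphic function. On the
ball of radius $4R$ about $y_0$ in $\C^n$ define
\[
\chi_k(zv+y)=\bigl(h_k(z-m(y)),\,\psi_2(y)\bigr).
\]
Then $\Phi\circ\chi_k-F_1(h_k(0))$ converges uniformly to the identity. By
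Cauchy's estimates, for large $k$ Lemma~\ref{lift} applies to
$x\mapsto\Phi(\chi_k(y_0+x))$ with the Euclidean norm, $\varepsilon=2R$ and
$M=2$. So $\Phi\circ\chi_k$ has a section over a ball of radius $R$.
Composing it with $\chi_k$ gives a section of $\Phi$.
\end{proof}

\section{Application to the Counting of Preimages}

In this section all $F_i$ are entire and nondegenerate. Then
$w(r)\ge\frac r2w(2)$ for $r\ge2$, so Proposition~\ref{basic} applies for
all large $r$. Also $I(r)\to\infty$. For large $r$ put
\[
L=L(r)=\log I(r),\qquad \eta=L^{-3},\qquad r'=re^{-\eta}.
\]
Lemma~\ref{borel}, applied to $u(x)=L(e^x)$, gives a set $E$ with
$\int_Edr/r<\infty$ such that for all large $r\notin E$
\begin{equation}\label{regular}
I(r')\ge(1-1/L)\,I(r),\qquad r-r'\ge r\eta/2 .
\end{equation}

\begin{theo}\label{count}
There are $c>0$ and $r_0$ such that for all $r\ge r_0$ and all $a\in A$:
\begin{itemize}
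\item[a)] $\nu(2r,a)\ge c_nV(r)$;
\item[b)] $\nu(r,a)\ge c\,V(r)\,L(r)^{-6n}$, if $r\notin E$;
\item[c)] $\nu(r,a)\ge c\,r^{n(n+1)}$.
\end{itemize}
The exponent in c) cannot be increased.
\end{theo}

\begin{proof}
For $\rho<R$ we have $B(R)\ge(R-\rho)^n\max_{\overline D_\rho^{\,n}}|J|$, and
hence
\[
\pi^nB(R)^2\ge\Bigl(\frac{R-\rho}{\rho}\Bigr)^{2n}I(\rho).
\]
With $(\rho,R)=(r,2r)$, Proposition~\ref{basic} gives a). With
$(\rho,R)=(r',r)$ and (\ref{regular}), it gives b).

For c) write $F_i'(s)=\sum_ka_{i,k}s^k$. We choose successively indices
$k_i\ge n-i$ for which $a_{1,k_1},\dots,a_{i,k_i}$ are independent. This is
possible because the $i-1$ vectors already chosen and the $n-i$ vectors
$a_{i,k}$ with $k<n-i$ span a proper subspace, whereas all the $a_{i,k}$
span $\C^n$. The coefficient of $\prod s_i^{k_i}$ in $J$ is
$\gamma=\det(a_{1,k_1},\dots,a_{n,k_n})\ne0$, and $\sum k_i\ge n(n-1)/2$.
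Cauchy's inequality on $D_{r/2}^n$ yields
$B(r)\ge|\gamma|(r/2)^{n(n+1)/2}$ for $r\ge2$. This proves c).

For $F_i(s)=(s,s^2,\dots,s^n)$ the components of $\Phi$ are the power sums,
so every fibre of $\Phi$ has at most $n!$ points. The set $\Phi(D_r^n)$ lies
in $\{|z_k|\le nr^k,\ k=1,\dots,n\}$, which contains $O(r^{n(n+1)})$ points
of $\pi^{-1}(a)$.
\end{proof}

Since $V(r)$ is the mean of $\nu(r,a)$, the leading constant in the next
theorem is best possible.

\begin{theo}\label{sharp}
Assume $\log w(r)/\log L(r)\to\infty$. Then for all large $r\notin E$ and
all $a\in A$
\[
\nu(r,a)\ge\Bigl(1-\frac2{L(r)}\Bigr)V(r).
\]
The assumption holds in each of the following cases:
\begin{itemize}
\item[a)] the components of the $F_i$ have order zero;
\item[b)] they have finite order, and no function $\ell\circ F_i$ with
$\ell\ne0$ linear is a polynomial.
\end{itemize}
\end{theo}

\begin{proof}
Let $S'$ be the set of $s\in D_{r'}^n$ with
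$|J(s)|^2\ge I(r)L^{-1}(\pi r^2)^{-n}$. The rest of $D_{r'}^n$ contributes at
most $I(r)/L$ to $I(r')$. So (\ref{regular}) gives
\[
\int_{S'}|J|^2\ge(1-2/L)\,I(r).
\]
For $s\in S'$ we obtain from (\ref{regular}) and (\ref{mean})
\[
P(s)\ge(\eta/2)^nL^{-1/2}B(r)=\theta B(r),\qquad\theta=2^{-n}L^{-3n-1/2}.
\]
Lemma~\ref{move} applies with this $\theta$ as soon as
$w(r)>2^{4n+3}\delta L^{6n+1}$. By assumption this holds for large $r$, and
the estimate follows.

In case a) we have $\log L(r)=o(\log r)$, while $w(r)\ge\frac r2w(2)$. In
case b) we have $\log L(r)=O(\log r)$. Fix $N$. For each $i$ the Taylor
coefficients $a_{i,k}$ with $k\ge N$ span $\C^n$, so finitely many of them
do. Cauchy's inequality then gives $w(r)\ge\gamma_Nr^N$ for $r\ge2$, with
$\gamma_N>0$. Hence $\log w(r)/\log r\to\infty$.
\end{proof}

\section{Intersections Versus Linearity in Dimension Two}

Let now $\dim A=2$, and let $f,g$ be holomorphic curves in $A$ with lifts
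$F,G$. A \emph{crossing} of $f$ and $g$ is a pair $(s,t)$ with $f(s)=g(t)$
and $\det(F'(s),G'(t))\ne0$. For $g=f$ we speak of a \emph{self-crossing};
then necessarily $s\ne t$. Different crossings may lie over the same point
of $A$.

\begin{theo}\label{bezout}
Two nonconstant entire curves $f,g:\C\to A$ have infinitely many
crossings, unless $F(\C)$ and $G(\C)$ lie in parallel affine lines.

If neither curve is straight, the number of crossings in $D_r^2$
satisfies the estimates of Theorem~\ref{count}, with $V(r)$ the mean number
of such crossings over all translates of $g$. In particular it is at least
$cr^6$ for large $r$.
\end{theo}

\begin{proof}
Take $F_1=F$ and $F_2=-G$. The crossings in $D_r^2$ are the points counted
by $\nu(r,0)$. The spaces $W_1,W_2$ are nonzero, so $J\equiv0$ only if they
are the same line. Now apply Theorems~\ref{picard} and~\ref{count}.
\end{proof}

\begin{theo}\label{inj}
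\leavevmode
\begin{itemize}
\item[a)] The injective entire curves in $A$ are exactly the maps
$t\mapsto\pi(b+tv)$ with $v\ne0$ and $\C v\cap\Lambda=\{0\}$.
\item[b)] An entire curve in $A$ which is not straight has at least $cr^6$
self-crossings in $D_r^2$ for large $r$, where $c>0$ depends on the curve.
The exponent is optimal.
\item[c)] Let $f$ be holomorphic near $\overline D_1$ and without
self-crossings. Then $F(D_{1/2})$ lies within distance $2^{13}\delta$ of an
affine complex line.
\end{itemize}
\end{theo}

\begin{proof}
The estimate in b) is Theorem~\ref{bezout} with $g=f$. For $F(s)=(s,s^2)$, a
self-crossing is determined by the lattice point $(s-t,s^2-t^2)$, and only
$O(r^6)$ lattice points can occur for $(s,t)\in D_r^2$.

If $f$ is entire and injective, it is straight by b). So $F(t)=b+h(t)v$
with $h$ entire and injective, and $h$ is affine. The map
$t\mapsto\pi(b+tv)$ is injective precisely when $\C v\cap\Lambda=\{0\}$.
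This proves a).

For c) apply Proposition~\ref{basic} with $F_1=F$, $F_2=-F$, $r=1$ and
$a=0$. Since $\nu(1,0)=0$, we have $w(1)\le2^{13}\delta$. Hence some linear
form $\ell$ of norm one satisfies $|\ell(F')|\le2^{14}\delta$ on $D_{1/2}$.
There $|\ell(F(s)-F(0))|\le2^{13}\delta$, and the left side is the distance
from $F(s)$ to the line $F(0)+\ker\ell$.
\end{proof}

\begin{rem}\rm
By a), an embedded disc in $A$ which is not straight, however small, is not
a uniform limit of injective entire curves. So the injective approximation
theorem of \cite{AF2} fails in dimension two even for embedded discs. By b),
every leaf uniformized by $\C$ of a Riemann surface lamination in $A$ is
straight. Part c) is analogous to Moser's theorem \cite{Mo} that minimal
solutions of periodic variational problems without self-intersections stay
at bounded distance from a hyperplane.

Compactness of the torus cannot simply be dropped. In $(\C^*)^2$ the curves
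$(e^s,\exp e^s)$ and $(e^t,2\exp e^t)$ are disjoint, and neither is straight.
\end{rem}

\end{document}
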